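\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mw}{\mathsf{w}}
\newcommand{\mpp}{\mathsf{p}}
\newcommand{\mq}{\mathsf{q}}
\newcommand{\mc}{\mathsf{c}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp stability times and energy transfer on irrational tori]{Sharp stability times and energy transfer for the cubic nonlinear Schr\"odinger equation on irrational tori}
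\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Staffilani and Wilson showed that, on an irrational rectangular torus, a solution of the defocusing cubic nonlinear Schr\"odinger equation (NLSE) that starts with size $\eps$ and Fourier support in a box keeps its modes outside the box below $\eps^\gamma$, $\gamma<3$, up to time $\eps^{-2}$. We prove the bound $C(\eps^3+\eps^5t)$ up to time $\eps^{-4+\nu}$, for any $\nu>0$, and show that it is attained on every irrational torus. At times of order $\eps^{-4}$, six-wave resonances can multiply the $H^s$ norm, $s>1$, by any prescribed factor. In particular, every irrational torus carries solutions that go from arbitrarily small to arbitrarily large Sobolev norm. On Diophantine tori we prove that all small regular solutions stay small up to time $c\eps^{-4}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec.intro}

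We study small solutions of the initial value problem
\begin{align}\label{NLS}
\left\{\begin{array}{ll} i\partial_t\psi=(\partial_x^2+\alpha\partial_y^2)\psi-|\psi|^2\psi, & (x,y)\in(\R/2\pi\Z)^2,\ t\in\R,\\ \psi(0)=\psi_0.\end{array}\right.
\end{align}
After rescaling, this is the defocusing cubic NLSE on a rectangular torus, and $\alpha>0$ is the square of the ratio of the sides. We call the torus irrational when $\alpha\notin\mathbb{Q}$, and our results concern this case. Smooth solutions are global \cite{BrG80}, and mass and energy control their $H^1$ norm. Growth of a higher norm therefore means that energy moves to high modes.

On the square torus such a transfer is produced by four-wave resonances, which act on a solution of size $\eps$ in a time of order $\eps^{-2}$. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT10} used them to construct solutions whose $H^s$ norm, $s>1$, goes from arbitrarily small to arbitrarily large; see also \cite{GK15}. Carles and Faou \cite{CF12} described the creation of high modes from finitely supported data. Recently Chen \cite{C26} constructed solutions whose $H^s$ norm tends to infinity.

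On an irrational torus the only resonant quartets are rectangles with sides parallel to the axes. Staffilani and Wilson \cite[Theorem 1]{SW} deduced that if $\psi_0$ has size $\eps$ and Fourier support in a fixed box, then the modes outside that box stay below $\eps^\gamma$, for any $\gamma<3$, up to time $\eps^{-2}$. They also suggested that any cascade would be driven by terms of higher order. Hrabski, Pan, Staffilani and Wilson \cite{HPSW} found conservation laws that confine a quasi-resonant truncation of \eqref{NLS} for all time. For the full equation, Xie \cite{X26} proved a bound $O(\eps^3)$ outside the box, and $O(\eps^{2j+1})$ on the $j$-th of a sequence of layers around it, for $t\le T\eps^{-2}$ with $T$ fixed. That paper also examines the limits of its result through a quintic example. Bernier and Camps \cite{BC25} obtained much longer stability times for most small data on non-rectangular tori, where the resonant quartets are trivial, and raised the case of Diophantine rectangular tori as a problem.

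In the direction of instability, Giuliani and Guardia \cite{GG22} transplanted the construction of \cite{CKSTT10} by approximating the torus with rational ones; see also \cite{G23}. For almost every torus they obtain growth by any factor, without smallness of the initial $H^s$ norm. They obtain growth from small to large for a set of tori of measure zero.

Here we determine how long the confinement of \cite{SW} lasts, and we show that a cascade can follow it on every irrational torus.

We write $k=(a,b)\in\Z^2$ and $\lambda_k=a^2+\alpha b^2$, and identify $\psi=\sum\hat\psi_ke^{i(ax+by)}$ with its sequence of coefficients. Then \eqref{NLS} reads $\dot z=X_H(z):=i\partial_{\bar z}H(z)$, with
\begin{align}\label{ham}
H(z)=\sum_k\lambda_k|z_k|^2+\tfrac12\sum_{k_1+k_2=k_3+k_4}z_{k_1}z_{k_2}\bar z_{k_3}\bar z_{k_4}=:H_0+P.
\end{align}
Let $\|z\|_s^2=\sum(1+\lambda_k)^s|z_k|^2$ and $|k|=\max(|a|,|b|)$. For an integer $M\ge1$ let $Q_M=\{|k|\le M\}$, and let $\Pi_M$ and $\Pi_M^\perp$ be the projections onto the modes inside and outside $Q_M$. Finally, set
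\[
\mathcal D(M,\eps)=\{\psi_0:\ \supp\hat\psi_0\subset Q_M,\ \|\psi_0\|_0\le\eps\}.
\]
All Sobolev norms are equivalent on this set.

\begin{theorem}\label{mainthm}
Let $\alpha$ be irrational and $M\ge1$.
\begin{enumerate}
\item[(i)] For all $s\ge0$ and $\nu>0$ there are $C,\eps_0>0$ such that, if $\eps<\eps_0$ and $\psi_0\in\mathcal D(M,\eps)$, then
\begin{align}\label{upper}
\|\Pi_M^\perp\psi(t)\|_s\le C(\eps^3+\eps^5t)
\end{align}
for $0\le t\le\eps^{-4+\nu}$.
\item[(ii)] If $M\ge7$, there are $c,\eps_0>0$ such that for each $\eps<\eps_0$ some $\psi_0\in\mathcal D(M,\eps)$ satisfies
\begin{align}\label{lower}
\sup_{0\le t'\le t}\ \sup_{k\notin Q_M}|\hat\psi_k(t')|\ge c(\eps^3+\eps^5t)
\end{align}
for all $1\le t\le c\eps^{-4}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $1<\gamma<3$. By (i), the conclusion $|\hat\psi_k(t)|<\eps^\gamma$, $k\notin Q_M$, of \cite{SW} holds up to time $c\eps^{\gamma-5}$, in place of $\eps^{-2}$. By (ii), for $M\ge7$ it can fail before time $C\eps^{\gamma-5}$. For $\gamma\le1$, conservation of mass gives $|\hat\psi_k(t)|\le\eps^\gamma$ at all times. Thus the optimal time is determined for each $\gamma<3$ and each irrational torus.
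\end{remark}

The next theorem describes what can happen at times of order $\eps^{-4}$.

\begin{theorem}\label{growth}
Let $\alpha$ be irrational, $s>1$ and $K>1$. There are $M,T,\eps_0>0$ such that for every $\eps<\eps_0$, \eqref{NLS} has a solution with
\[
\supp\hat\psi_0\subset Q_M,\qquad\|\psi_0\|_s\le\eps,\qquad\|\psi(T\eps^{-4})\|_s\ge K\eps.
\]
\end{theorem}

\begin{corollary}\label{smalllarge}
Let $\alpha$ be irrational and $s>1$. For every $A>1$ there are a smooth solution of \eqref{NLS} and a time $t>0$ with $\|\psi(0)\|_s\le1/A$ and $\|\psi(t)\|_s\ge A$.
\end{corollary}

For almost every torus we can reach the time $c\eps^{-4}$ and remove the assumption on the support. Call $\alpha$ Diophantine if $|m+\alpha n|\ge c|n|^{-\tau_0}$ for some $c>0$, $\tau_0\ge1$ and all integers $m$ and $n\ne0$.

\begin{theorem}\label{dioph}
Let $\alpha$ be Diophantine and $s\ge16\tau_0^2+2$. There are $c,C,\eps_0>0$ such that $\|\psi_0\|_s\le\eps<\eps_0$ implies $\|\psi(t)\|_s\le C\eps$ for $0\le t\le c\eps^{-4}$. Moreover, for such $\alpha$, Theorem \ref{mainthm}(i) holds for $0\le t\le c\eps^{-4}$, for every $s\ge0$, with $c=c(\alpha,M,s)>0$.
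\end{theorem}

\begin{remark}
Theorems \ref{growth} and \ref{dioph} show that $\eps^{-4}$ is the exact stability time of the origin, in high regularity, on Diophantine rectangular tori. We do not know whether $\eps^{-4+\nu}$ can be replaced by $c\eps^{-4}$ in Theorem \ref{mainthm}(i) for all Liouville $\alpha$. We have not tried to lower the threshold $M\ge7$, and we do not construct unbounded orbits.
\end{remark}

For the upper bound we show that the solution is negligible outside a larger fixed box. Only finitely many small divisors then matter, and the conservation laws of \cite{HPSW} apply.

The lower bounds come from six-wave resonances. These drive the energy transfer for the quintic NLSE \cite{GT12,HP15}. For \eqref{NLS} there is an obstacle: the quartic terms are much larger, and they destroy a six-wave resonance as soon as the amplitudes change. We restrict to solutions with $\psi(-x,y+\pi)=\psi(x,y)$, concentrated on two rows of $\Z^2$. There the quartic normal form is an \emph{indefinite} quadratic form in the actions, and we move along a line on which it is constant. Such lines are known as diffusion channels. They go back to Nekhoroshev \cite{N77}, and Giuliani \cite{G21} used them for resonant PDEs on the circle. For Theorem \ref{growth} we build a channel out of a cycle of $N$ resonances that all act at the same rate. It collects the energy of about $N$ low modes in a single high mode.

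Section \ref{sec.primer} treats channels in finite dimensions. Section \ref{sec.birkhoff} gives the normal form, Section \ref{sec.resonances} studies its resonances and constructs the cycle, and Section \ref{sec.dynamics} reduces \eqref{NLS} to a finite dimensional system. Theorems \ref{mainthm} and \ref{growth} are proved in Sections \ref{sec.proof} and \ref{sec.growth}, and Theorem \ref{dioph} in Appendix \ref{app.A}. Implicit constants may depend on all fixed parameters, but not on $\eps$, on $\delta=\eps^2$, or on time.

\section{Primer on Diffusion Channels}\label{sec.primer}

Let $\mathcal L$ be a symmetric nonnegative $N\times N$ matrix whose kernel is spanned by $\one=(1,\dots,1)$. For small $\delta$, the Hamiltonian $-\frac1{2\delta}J\cdot\mathcal LJ+f(J,\theta)$ holds actions that start on the line $\R\one$ close to it, and lets them move along it. This resembles motion under a strong constraining force \cite{RU57}. We need to allow errors, so we consider $C^1$ curves $(J,\theta)(\tau)\in\R^N\times\R^N$ with
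\begin{align}\label{model}
J'=-\partial_\theta(f+\delta g)+O(\delta^2),\qquad\theta'=-\delta^{-1}\mathcal LJ+\partial_Jf+O(\delta),
\end{align}
where $f,g$ are smooth functions of $(J,\theta)$.

\begin{definition}
Put $F(\sigma,\theta)=f(\sigma\one,\theta)$. A {\bf channel orbit} of $F$ is a smooth curve $(\sigma,\vartheta):[0,T]\to\R\times\R^N$ along which
\[
\sigma'\one=-\partial_\theta F,\qquad\one\cdot\vartheta'=\partial_\sigma F,\qquad\partial_\theta^2F\text{ is negative definite}.
\]
\end{definition}

By the second identity there is a unique $J^{(1)}(\tau)\perp\one$ with $\mathcal LJ^{(1)}=\partial_Jf(\sigma\one,\vartheta)-\vartheta'$.

\begin{lemma}\label{shadow}
Fix a channel orbit. Suppose that $(J,\theta)$ satisfies \eqref{model} on $[0,T_*]$, $T_*\le T$, and that $(J,\theta)=(\sigma\one+\delta J^{(1)},\vartheta)+O(\delta^2)$ at $\tau=0$. Then, for small $\delta$, we have $(J,\theta)=(\sigma\one,\vartheta)+O(\delta)$ on $[0,T_*]$, uniformly in $T_*$.
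\end{lemma}

\begin{proof}
Set $X=J-\sigma\one-\delta J^{(1)}$, $Y=\theta-\vartheta$, $e=|X|+|Y|+\delta$, and
\[
U=-\partial_\theta(f+\delta g)(J,\theta)-(\sigma\one+\delta J^{(1)})',\qquad G=-\partial^2_\theta f(\sigma\one,\vartheta)>0.
\]
Then $U=GY+O(|X|+|Y|^2+\delta)$. Hence $e$ is comparable to $|X|+|U|+\delta$ as long as $e$ is below a small constant. By \eqref{model} and the choice of $J^{(1)}$,
\[
X'=U+O(\delta^2),\qquad Y'=-\delta^{-1}\mathcal LX+O(e).
\]
Differentiating $U$, and using the derivative of the identity $\sigma'\one=-\partial_\theta f(\sigma\one,\vartheta)$, we get
\[
U'=-\delta^{-1}(G+O(e))\mathcal LX+O(e).
\]
Let $\mathcal E=\delta^{-1}X\cdot\mathcal LX+U\cdot G^{-1}U+|X|^2+\delta^2$. Then $e^2\lesssim\mathcal E$, $|\mathcal LX|^2\lesssim\delta\mathcal E$ and $\mathcal E(0)\lesssim\delta^2$. In $\mathcal E'$ the two terms $\pm2\delta^{-1}U\cdot\mathcal LX$ cancel, so
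\[
\mathcal E'\lesssim\mathcal E+\delta|\mathcal LX|+\delta^{-1}e|U||\mathcal LX|\lesssim\mathcal E+\delta^{-1/2}\mathcal E^{3/2}.
\]
While $\mathcal E\le\delta$, Gronwall's inequality gives $\mathcal E\lesssim\delta^2$. A continuity argument concludes the proof.
\end{proof}

\begin{lemma}\label{orbit}
Let $\eta>0$, $0<\sigma_0<\sigma_1<1/4$, and
\begin{align}\label{F0}
F_0(\sigma,\theta)=2\eta\,\sigma(1-\sigma)\sum_{n=1}^N(-1)^n\cos\theta_n.
\end{align}
If a positive multiple of a smooth function $F$ is close enough to $F_0$ in $C^3([\sigma_0/2,2\sigma_1]\times\R^N)$, then $F$ has a channel orbit on which $\sigma$ increases from $\sigma_0$ to $\sigma_1$.
\end{lemma}

\begin{proof}
A positive factor only rescales time, so assume that $F$ is close to $F_0$. Write $\theta_n=n\pi+\phi+\theta_n^\perp$ with $\theta^\perp\perp\one$. For $|\phi|<\pi/2$ and $\theta^\perp=0$ we have $\partial_{\theta^\perp}F_0=0$ and $\partial_\theta^2F_0<0$. On any fixed compact set of such $(\sigma,\phi)$, the implicit function theorem gives a small solution $\theta^\perp(\sigma,\phi)$ of $\partial_{\theta^\perp}F=0$. Let $E(\sigma,\phi)$ be the value of $F$ there. Each solution of
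\[
N\sigma'=-\partial_\phi E,\qquad N\phi'=\partial_\sigma E
\]
gives a channel orbit. For $F_0$ this system is
\[
\sigma'=2\eta\sigma(1-\sigma)\sin\phi,\qquad\phi'=2\eta(1-2\sigma)\cos\phi.
\]
The solution starting at $(\sigma_0,\pi/4)$ has $\pi/4\le\phi<\pi/2$ while $\sigma<1/2$. It therefore passes $\sigma_1$ in finite time, with $\sigma'>0$ throughout. The same holds for $F$, by continuous dependence on the vector field.
\end{proof}

\section{Birkhoff Normal Forms}\label{sec.birkhoff}

By a \emph{tuple} we mean $\kk=(k_1,\dots,k_{2n})$ satisfying the momentum condition $k_1+\dots+k_n=k_{n+1}+\dots+k_{2n}$. Its first $n$ and last $n$ entries form its two \emph{sides}. For $\mu:\Z^2\to\R$ put
\[
z^\kk=\prod_{i\le n}z_{k_i}\prod_{i>n}\bar z_{k_i},\quad\mu[\kk]=\sum_{i\le n}\mu(k_i)-\sum_{i>n}\mu(k_i),\quad\mathcal N_\mu(z)=\sum_k\mu(k)|z_k|^2,
\]
and let $\Omega(\kk)=\lambda[\kk]=a^2[\kk]+\alpha b^2[\kk]$. The derivative of $F$ along $X_G$ is $\{F,G\}=i\sum_k(\partial_{z_k}F\,\partial_{\bar z_k}G-\partial_{\bar z_k}F\,\partial_{z_k}G)$, and
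\begin{align}\label{bracket}
\{z^\kk,\mathcal N_\mu\}=i\mu[\kk]z^\kk.
\end{align}
We estimate sums over tuples by Young's inequality, placing any two factors in $\ell^2$ and the others in $\ell^1$.

Let $\mathcal P_{2n}$ be the class of real-valued polynomials $\sum F_\kk z^\kk$ of degree $2n$ with bounded coefficients. Let $\mathcal G$ be the symmetry $\psi(x,y)\mapsto\psi(-x,y+\pi)$ of \eqref{NLS}, so that $(\mathcal Gz)_{(a,b)}=(-1)^bz_{(-a,b)}$. The following lemma is standard; see \cite{BG06}. As in \cite{SW}, we avoid small divisors by keeping the nearly resonant terms.

\begin{lemma}[Birkhoff Normal Form of Order $2r$]\label{bnf}
Fix $r\ge4$ and $0<\rho\le1$. There is an analytic canonical transformation $\mathscr T$ near the origin of $\ell^1$ such that
\[
H\circ\mathscr T=H_0+Z_4+\dots+Z_{2r}+\mathscr R.
\]
Here $Z_{2n}\in\mathcal P_{2n}$ contains only tuples with $|\Omega|<\rho$, and $Z_4$ is the corresponding part of $P$. Moreover:
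\begin{enumerate}
\item For all $s\ge0$, $\|\mathscr T^{\pm1}(z)-z\|_s\lesssim\|z\|_{\ell^1}^2\|z\|_s$ and $\|X_{\mathscr R}(z)\|_s\lesssim\|z\|^{2r}_{\ell^1}\|z\|_s$.
\item $\mathscr T$ preserves $\|\cdot\|_0$ and commutes with $\mathcal G$.
\item If $\supp z\subset Q_M$ and $n\ge1$, then $\|\Pi^\perp_{(2n-1)M}\mathscr T^{\pm1}(z)\|_{\ell^1}\lesssim\|z\|_{\ell^1}^{2n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a Poisson bracket the contracted index is determined by momentum, so $\{\mathcal P_{2n},\mathcal P_{2m}\}\subset\mathcal P_{2n+2m-2}$. For $F\in\mathcal P_{2n}$, Young's inequality gives $\|X_F(z)\|_s\lesssim\|z\|_{\ell^1}^{2n-2}\|z\|_s$, and the same with $\ell^1$ in place of $H^s$. If $n\ge2$, the flow $\Phi$ of $F$ at times in $[-1,1]$ is therefore analytic on a ball of $\ell^1$. By Gronwall's inequality it satisfies the first bound in (1), and
\[
\|D\Phi(z)^{\pm1}v\|_s\lesssim\|v\|_s+\|z\|_{\ell^1}\|z\|_s\|v\|_{\ell^1}.
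\]
For $n=2,\dots,r$ in turn, let $\sum F_\kk z^\kk$ be the term of degree $2n$ of the current Hamiltonian, and compose with the time one flow of
\[
\chi_{2n}=\sum_{|\Omega(\kk)|\ge\rho}\frac{F_\kk}{i\Omega(\kk)}z^\kk\in\mathcal P_{2n}.
\]
By \eqref{bracket}, $\{H_0,\chi_{2n}\}\in\mathcal P_{2n}$ cancels the terms of degree $2n$ with $|\Omega|\ge\rho$. By Taylor's formula, $\mathscr R$ is a finite sum of averages of functions $F\circ\Phi$, where $F\in\mathcal P_{2n}$, $n>r$, and $\Phi$ is a composition of such flows. Since $X_{F\circ\Phi}=(D\Phi)^{-1}X_F\circ\Phi$, we get (1). Each $\chi_{2n}$ is invariant under $\mathcal G$ and under phase rotations, which gives (2). By momentum, the Taylor term of degree $2n-1$ of $\mathscr T^{\pm1}$ maps sequences supported in $Q_M$ to sequences supported in $Q_{(2n-1)M}$, which gives (3).
\end{proof}

\section{Resonances}\label{sec.resonances}

A tuple is \emph{resonant} if $\Omega(\kk)=0$. Since $\alpha$ is irrational, this means that $a^2[\kk]=b^2[\kk]=0$. For a quartet,
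\begin{align}\label{omega4}
\Omega(\kk)=-2\big[(a_1-a_3)(a_2-a_3)+\alpha(b_1-b_3)(b_2-b_3)\big].
\end{align}
Thus a resonant quartet has $\{a_1,a_2\}=\{a_3,a_4\}$ and $\{b_1,b_2\}=\{b_3,b_4\}$, as shown in \cite{SW}. This gives the conservation laws of \cite{HPSW}:
\begin{align}\label{separable}
\mu[\kk]=0\quad\text{if $\kk$ is a resonant quartet and }\mu(a,b)=\mu^{(1)}(a)+\mu^{(2)}(b).
\end{align}
We will apply this to the weights $\mu_M(a,b)=1_{|a|>M}+1_{|b|>M}$.

\subsection{Near resonances}
Given $r$ and an integer $L\ge1$, we use Lemma \ref{bnf} with the threshold
\begin{align}\label{rho}
\rho=\min\big\{|m+\alpha n|:\ (m,n)\in\Z^2\setminus\{0\},\ \min(|m|,|n|)\le200rL^2\big\}\in(0,1].
\end{align}

\begin{lemma}\label{barrier}
There is an integer $C_0=C_0(r,\alpha)\ge2$ with the following property. Let $M\ge1$ and $M'=C_0M^2\le L$. Let $\kk$ be a tuple of length at most $2r$ with $|\Omega(\kk)|<\rho$ and $\mu_{M'}[\kk]\ne0$. Then:
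\begin{enumerate}
\item[(i)] at least three entries lie outside $Q_M$, one of them outside $Q_{M'}$;
\item[(ii)] if $\kk$ is a quartet, at least three entries lie outside $Q_{M'}$, one of them outside $Q_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Some entry $k=(a,b)$ lies outside $Q_{M'}$. For $C_0>2r$, momentum forces a second entry $k'=(a',b')$ outside $Q_M$. Suppose that all the others lie in $Q_M$. If $k,k'$ are on the same side, then $|\Omega|\ge\min(1,\alpha)M'^2-r(1+\alpha)M^2\ge1$ for large $C_0$, a contradiction. So they are on opposite sides, $|k-k'|\le2rM$, and $\mu_{M'}(k)\ne\mu_{M'}(k')$. In one coordinate, say the first, exactly one of $|a|,|a'|$ then exceeds $M'$. Hence $2M'<|a^2-a'^2|\le4M'^2$, and so $0<|a^2[\kk]|\le5L^2$. This gives $|\Omega|\ge\rho$, again a contradiction.

(ii) By \eqref{separable}, $\kk$ is not resonant, so $|a^2[\kk]|$ and $|b^2[\kk]|$ exceed $200L^2$. Some entry therefore has $|a|>10L$, and by momentum another has $|a|>3L$. The same holds for $b$. If two entries were in $Q_{M'}$, the other two would have both coordinates larger than $3L$ in absolute value, and $\mu_{M'}$ would equal $2$ at both. They would then be on the same side, and $|\Omega|\ge16L^2$, a contradiction.
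\end{proof}

Let $P_\Omega$ be the part of $P$ with $\Omega(\kk)=\Omega$, and put
\[
S_{k,\Omega}(z)=\partial_{\bar z_k}P_\Omega=\sum_{\substack{k_1+k_2-k_3=k\\ \Omega(k_1,k_2,k_3,k)=\Omega}}z_{k_1}z_{k_2}\bar z_{k_3}.
\]

\begin{lemma}\label{sextic}
On sequences supported in $Q_L$, each $Z_{2n}$ contains only resonant tuples, and
\begin{align}\label{Z6}
Z_4=P_0,\qquad Z_6=\sum_{k\in\Z^2}\sum_{\Omega\ne0}\frac{|S_{k,\Omega}|^2}{\Omega}.
\end{align}
\end{lemma}

\begin{proof}
For tuples in $Q_L$, and for quartets in $Q_{3L}$, \eqref{rho} shows that $|\Omega|<\rho$ only if $\Omega=0$. After the first step of the normal form, the sextic term is $\{Z_4,\chi_4\}+\frac12\{P-Z_4,\chi_4\}$. On our sequences it involves only quartets in $Q_{3L}$. Its resonant part is therefore
\[
\frac12\sum_{\Omega\ne0}\frac{\{P_{-\Omega},P_\Omega\}}{i\Omega}=\frac12\sum_{\Omega\ne0}\sum_k\frac{|S_{k,\Omega}|^2-|S_{k,-\Omega}|^2}{\Omega},
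\]
where we used $P_{-\Omega}=\overline{P_\Omega}$. This is \eqref{Z6}.
\end{proof}

In the rest of this section $Z_4$ and $Z_6$ denote the expressions \eqref{Z6}, which do not depend on $r$ or $L$.

\subsection{Two rows}
Let $\mathcal K$ be the space of finitely supported $z$ with $\mathcal Gz=z$ that vanish off the rows $b=0$ and $b=1$. Such a $z$ is even in $a$ on the first row and odd on the second. Choose a representative $j$ of each pair $(\pm a,b)$ with $a\ne0$, $b\in\{0,1\}$, and put $u_j=\sqrt2z_j$. Put also $u_{(0,0)}=z_{(0,0)}$. These are unitary coordinates on $\mathcal K$, and we call $I_j=|u_j|^2$ the actions. For $j\ne(0,0)$, let $j^*$ be the representative with the same $|a|$ in the other row. For a finite set $\Lambda$ of representatives, we regard $\CC^\Lambda$ as a subspace of $\mathcal K$.

\begin{lemma}\label{rows}
On $\mathcal K$ we have $Z_4=\|z\|_0^4+h(I)$, where
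\[
h(I)=-\tfrac12I_{(0,0)}^2-\tfrac14\sum_{j\ne(0,0)}(I_j^2+2I_jI_{j^*}).
\]
\end{lemma}

\begin{proof}
The quartets with $\{k_1,k_2\}=\{k_3,k_4\}$ contribute $\|z\|_0^4-\frac12\sum|z_k|^4$. The nondegenerate rectangles contribute
\[
2\sum_{a\ne a'}z_{(a,0)}\bar z_{(a,1)}z_{(a',1)}\bar z_{(a',0)}=2\Big|\sum_az_{(a,0)}\bar z_{(a,1)}\Big|^2-2\sum_a|z_{(a,0)}z_{(a,1)}|^2.
\]
The first sum on the right vanishes, since its terms are odd in $a$.
\end{proof}

The frequencies $\omega_j=\partial h/\partial I_j$ are thus the linear functions
\begin{align}\label{freq}
\omega_j(I)=-\tfrac12(I_j+2I_{j^*}),\qquad\omega_{(0,0)}(I)=-I_{(0,0)}.
\end{align}

\subsection{A cycle of six-wave resonances}
If $\psi$ solves \eqref{NLS} with parameter $n_0^2\alpha$, where $n_0$ is a positive integer, then $\psi(t,x,n_0y)$ solves it with parameter $\alpha$ and has the same norms $\|\cdot\|_s$. We use this freedom to make selected denominators in \eqref{Z6} much smaller than the rest. Anisotropic dilations of the lattice are also used in \cite{GG22}.

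\begin{proposition}\label{cycle}
Let $N\ge4$ be even and $\kappa_0>0$. There are positive integers $n_0,D$ and a set
\[
\Lambda=\{\mw_n,\mpp_n,\mq_n,\mc_n^+,\mc_n^-:\ n\in\Z/N\Z\}\subset(\Z\setminus\{0\})\times\{0,1\}
\]
such that the following holds when $\alpha$ is replaced by $n_0^2\alpha$.
\begin{enumerate}
\item[(i)] The points $\mc_n^+$ and $\mc_n^-$ have the same $|a|$ and lie in different rows. Otherwise the $5N$ points have distinct $|a|$.
\item[(ii)] We have $\lambda_j\le20ND^2$ for all $j\in\Lambda$, $\lambda_j\le20D^2$ for $j=\mpp_n,\mc_n^\pm$, and $\lambda_{\mq_N}\ge ND^2$.
\item[(iii)] Take the points of $\Lambda$ as representatives. A positive multiple of $Z_6|_{\CC^\Lambda}$ has all its coefficients within $\kappa_0$ of those of
\begin{align}\label{f0}
f_0(u)=\sum_{n=1}^N(-1)^n\big|u_{\mw_{n+1}}u_{\mq_n}\bar u_{\mw_n}+u_{\mpp_n}u_{\mc_n^-}\bar u_{\mc_n^+}\big|^2.
\end{align}
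\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: real configurations.} For $0<w_1<\dots<w_N$ and $\beta_n>0$, with indices modulo $N$, define $d_n=w_{n+1}-w_n$ and
\[
q_n=w_n-\frac{\beta_n}{d_n},\qquad x_n=w_{n+1}-\frac{\beta_n}{d_n},\qquad p_n=\sqrt{x_n^2+2\beta_n},\qquad c_n=\frac{p_n-x_n}2.
\]
Each of the triples $(a_1,a_2,a_3)=(w_{n+1},q_n,w_n)$ and $(p_n,-c_n,c_n)$ satisfies
\begin{align}\label{triples}
a_1+a_2-a_3=x_n,\qquad(a_1-a_3)(a_2-a_3)=-\beta_n.
\end{align}
We call these triples \emph{special}, together with those obtained by exchanging $a_1,a_2$ or changing all three signs.

Take $\beta_n=2$ and $w_n=2\sqrt n$ for $1\le n\le N$. Then $x_n=-q_n=\sqrt{n+1}-\sqrt n$ for $n<N$, while $x_N=2+(\sqrt N-1)^{-1}$ and $q_N=2\sqrt N+(\sqrt N-1)^{-1}$. Hence, at and near this point,
\begin{align}\label{sizes}
0<c_n<1,\quad p_n<4,\quad w_n,|q_n|<3\sqrt N,\quad q_N>\sqrt N,\quad2c_n+d_n\ne0.
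\end{align}

\emph{Step 2: genericity.} Keep all $\beta_n=2$. We claim that for a dense set of $w$:
\begin{enumerate}
\item[(G1)] the $8N$ numbers $\pm w_n,\pm q_n,\pm p_n,\pm c_n$ are distinct, and so are the $2N$ numbers $\pm x_n$;
\item[(G2)] a triple of these $8N$ numbers with $(a_1-a_3)(a_2-a_3)=-2$ is special.
\end{enumerate}
These conditions say that finitely many real analytic functions on the connected cone $0<w_1<\dots<w_N$ do not vanish. It suffices to show that none vanishes identically. Take $w=R\hat w$, with the $\hat w_n$ algebraically independent over $\mathbb Q$, and let $R\to\infty$. Each of the $8N$ numbers equals $Ra'+a''/R+O(R^{-3})$, where, up to a common sign,
\[
\begin{array}{c|cccc}
 & w_n & q_n & p_{n-1} & c_{n-1}\\ \hline
a' & \hat w_n & \hat w_n & \hat w_n & 0\\
a'' & 0 & -2/\hat d_n & 2/\hat w_n-2/\hat d_{n-1} & 1/\hat w_n
\end{array}
\]
and $\hat d_n=\hat w_{n+1}-\hat w_n$. The pairs $(a',a'')$ are distinct, and $x_n/R\to\hat w_{n+1}$. This proves (G1).

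Suppose that $(a_1-a_3)(a_2-a_3)=-2$ for all large $R$. After exchanging $a_1,a_2$ if necessary, we have $a_2'=a_3'$ and $(a_1'-a_3')(a_2''-a_3'')=-2$. This is an identity of rational functions of $\hat w$, so $a_2''-a_3''$ has poles on exactly one hyperplane. By the table, up to sign, $(a_2,a_3)$ is $(q_n,w_n)$, $(-c_n,c_n)$ or $(w_n,q_n)$. In the first two cases the equation determines $a_1$, and the triple is special. The third case gives $a_1'=2\hat w_n-\hat w_{n+1}$, which does not occur in the table. This proves (G2).

\emph{Step 3: integer configurations.} Fix such a $w$ satisfying \eqref{sizes}. Introduce a further parameter $\alpha'\le3$. There are $c_*>0$ and a neighborhood of the point $(w,\ \beta_n=2,\ \alpha'=2)$ on which \eqref{sizes} and (G1) hold, and on which
\begin{align}\label{gap}
\begin{aligned}
|(a_1-a_3)(a_2-a_3)+\alpha'|&\ge c_*&&\text{for nonspecial triples},\\
|(a_1-a_3)(a_2-a_3)|&\ge c_*&&\text{if }a_3\notin\{a_1,a_2\}.
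\end{aligned}
\end{align}
The relation $\beta_n=2c_n(x_n+c_n)$ is equivalent to
\[
\beta_n=\frac{2c_nd_n(w_{n+1}+c_n)}{2c_n+d_n}.
\]
So $(w,c)$ can replace $(w,\beta)$ as local coordinates. If they are rational, so are $\beta_n$, $q_n$, $x_n$ and $p_n=x_n+2c_n$. For small $\kappa>0$ we can therefore choose a rational configuration, and an $\alpha'$ with $\sqrt{\alpha'/\alpha}\in\mathbb Q$, in this neighborhood, such that
\[
|\beta_n-\alpha'-(-1)^n\kappa|\le\kappa^2\qquad\text{for all }n.
\]
Let $D$ be a common denominator of these rational numbers and $n_0=D\sqrt{\alpha'/\alpha}$, so that $n_0^2\alpha=D^2\alpha'$. Let $\bar n\in\{0,1\}$ be the parity of $n$, and define
\begin{gather*}
\mw_n=(Dw_n,\bar n),\qquad\mc_n^+=(Dc_n,\bar n),\\
\mq_n=(Dq_n,1-\bar n),\qquad\mpp_n=(Dp_n,1-\bar n),\qquad\mc_n^-=(-Dc_n,1-\bar n).
\end{gather*}
Then (i) follows from (G1), and (ii) from \eqref{sizes}.

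\emph{Step 4: the sextic term.} Consider the triples $(k_1,k_2,k_3)$ that enter \eqref{Z6} for $z\in\CC^\Lambda$. The product $(b_1-b_3)(b_2-b_3)$ equals $1$ if $b_1=b_2\ne b_3$, and $0$ otherwise. By \eqref{omega4} and \eqref{gap}, every nonzero $\Omega$ satisfies $|\Omega|\ge2c_*D^2$, with the exception of the triples
\[
(\mw_{n+1},\mq_n,\mw_n)\qquad\text{and}\qquad(\mpp_n,\mc_n^-,\mc_n^+),
\]
up to exchanging the first two entries and reflecting $a\mapsto-a$. By \eqref{triples}, these two triples have the same output $k=(Dx_n,2-3\bar n)$ and the same divisor
\[
\Omega_n=2D^2(\beta_n-\alpha')=2D^2\kappa\big((-1)^n+O(\kappa)\big).
\]
The $2N$ outputs, including the reflected ones, are distinct by (G1). At each of them $|S_{k,\Omega_n}|$ equals $2\cdot2^{-3/2}$ times the $n$-th modulus in \eqref{f0}. Hence $2D^2\kappa Z_6=f_0+O(\kappa)$ on $\CC^\Lambda$, coefficient by coefficient, with a constant independent of $\kappa$ and $D$. Taking $\kappa$ small gives (iii).
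\end{proof}

\section{Dynamics}\label{sec.dynamics}

\subsection{Reduction to finitely many modes}
We first show that weak concentration in one box implies very strong concentration in a larger one. The proof gains a power of $\eps$ from each box to the next. Such a hierarchy was obtained in \cite{X26} for $t\lesssim\eps^{-2}$.

\begin{proposition}\label{reduction}
Fix $M\ge1$, $R,T>0$, $\nu\in(0,1]$ and an integer $s\ge2$. There are $r$ and $L\ge M$ such that the following holds for small $\eps$. Let $\psi_0\in\mathcal D(M,R\eps)$ and $t_*\le T\eps^{-4}$, and assume that
\begin{align}\label{weak}
\|\Pi_M^\perp\psi(t)\|_0\le\eps^{1+\nu}\qquad\text{on }[0,t_*].
\end{align}
Then $z=\mathscr T^{-1}(\psi)$ is defined on $[0,t_*]$. Its low part $z^l=\Pi_Lz$ satisfies $\|\psi-z^l\|_s\lesssim\eps^3$ and
\begin{align}\label{finite}
\dot z^l=\Pi_LX_{H_0+Z_4+Z_6+Z_8}(z^l)+O(\eps^9).
\end{align}
\end{proposition}

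\begin{proof}
Take $r=s+10$, $M_0=2rM$ and $M_{j+1}=C_0M_j^2$. Let $L=M_{j_*}$, where $j_*\nu\ge2r$, and let $\rho$ be given by \eqref{rho}. We work under the bootstrap assumption
\begin{align}\label{boot}
\|\Pi_L^\perp z\|_{\ell^1}\le\eps^4,
\end{align}
which holds initially by Lemma \ref{bnf}(3). Conservation of mass, \eqref{weak} and Lemma \ref{bnf}(1) then give $\|z\|_{\ell^1}\lesssim\eps$ and $\|\Pi_M^\perp z\|_{\ell^1}\lesssim\eps^{1+\nu}$. In particular $z$ stays in the domain of $\mathscr T$.

\emph{A crude bound in high norms.} Let $\mu=(1+\lambda)^p$, with $p\ge1$ an integer, and let $|\Omega(\kk)|<\rho$. Denote by $\ell_1\ge\ell_2\ge\cdots$ the numbers $1+\lambda_{k_i}$. Momentum gives $\ell_1\lesssim\ell_2$, so $|\mu[\kk]|\lesssim(\ell_1\ell_2)^{p/2}$. If at most two entries lie outside $Q_L$, then $\ell_3\lesssim1$. In that case $|\Omega|<1$ gives $\ell_1\lesssim1$ if the two largest entries are on the same side, and $\ell_1-\ell_2\lesssim1$ otherwise, so that $|\mu[\kk]|\lesssim(\ell_1\ell_2)^{(p-1)/2}$. If three entries lie outside $Q_L$, we apply \eqref{boot} to one that is not among the two largest. By \eqref{bracket} and Lemma \ref{bnf}(1),
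\[
\tfrac d{dt}\|z\|_p^2\lesssim\eps^2\|z\|_{p-1}^2+\eps^5\|z\|_p^2.
\]
Since $t_*\le T\eps^{-4}$, induction on $p$ gives $\|z\|_p\lesssim\eps^{1-p}$.

\emph{Decay of the tails.} Let $E_j=\mathcal N_{\mu_{M_j}}(z)^{1/2}$, which is comparable to $\|\Pi_{M_j}^\perp z\|_0$. For $j<j_*$ we apply Lemma \ref{barrier}, using (ii) for $Z_4$ and (i) for $Z_6,\dots,Z_{2r}$. We obtain
\[
\tfrac d{dt}E_{j+1}^2\lesssim\eps^5E_{j+1}^2+\eps^{4+\nu}E_jE_{j+1}+\eps^{2r+1}E_{j+1}.
\]
We have $E_{j+1}\le E_j$, and $E_{j+1}(0)\lesssim\eps^{2r+1}$ by Lemma \ref{bnf}(3). Therefore
\[
\sup E_{j+1}\lesssim\eps^\nu\sup E_j+\eps^{2r-3},
\]
and so $E_{j_*}\lesssim\eps^{2r-3}$. By interpolation,
\[
\|\Pi_L^\perp z\|_s\le\|\Pi_L^\perp z\|_0^{1/2}\|z\|_{2s}^{1/2}\lesssim\eps^{r-s-1}=\eps^9.
\]
Since $s\ge2$, this improves \eqref{boot} and closes the bootstrap. Both conclusions now follow from Lemma \ref{bnf}(1).
\end{proof}

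\subsection{Averaging over the quartic flow}
Let $\Lambda\subset Q_{M_\Lambda}$ be a set of representatives with $a\ne0$, and let $u^\perp$ denote the coordinates on $\mathcal K$ that are not in $\Lambda$. The \emph{harmonic} of a monomial $\prod u_j^{n_j}\bar u_j^{n_j'}$ is $m=n-n'$. Let $V$ be a subspace of $\{m\in\R^\Lambda:\sum m_j=0\}$. Let $f$ be the sum of the monomials of $Z_6|_{\CC^\Lambda}$ whose harmonics lie in $V$. Finally, let $\Gamma\subset[0,\infty)^\Lambda$ be a compact set of actions, extended by zero off $\Lambda$. We use two conditions.
\begin{enumerate}
\item[(H1)] If a monomial of $Z_6|_{\mathcal K}$ has degree at most one in $u^\perp,\bar u^\perp$ and harmonic $m\notin V$, then $m\cdot\omega$ has no zero on $\Gamma$.
\item[(H2)] $\Gamma\subset(0,\infty)^\Lambda$, and $m\cdot\omega$ has no zero on $\Gamma$ for any $m\in\Z^\Lambda\setminus V$ with $\sum|m_j|\le12$.
\end{enumerate}
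By \eqref{freq}, for $j\notin\Lambda$ we have on $\Gamma$
\begin{align}\label{outer}
\omega_j=2\omega_{j^*}\ \text{ if }j^*\in\Lambda,\qquad\omega_j=0\ \text{ otherwise}.
\end{align}
For a monomial of degree one in $u^\perp,\bar u^\perp$, it follows that $m\cdot\omega=m'\cdot\omega$ for some $m'\in\Z^\Lambda$ with $\sum m_j'=\pm1$ and $\sum|m_j'|\le7$. Hence (H2) implies (H1).

Recall that $\delta=\eps^2$. A prime on a curve denotes the derivative in the slow time $\tau=\eps^4t$.

\begin{proposition}\label{averaging}
Assume {\rm(H1)} and fix $T,s>0$. There is a neighborhood $\mathcal U$ of $\Gamma$ such that the following holds for small $\eps$. Let $\zeta^0\in\CC^\Lambda$ have actions within $O(\delta)$ of $\Gamma$. In each case below there is a $C^1$ curve $\zeta(\tau)\in\CC^\Lambda$, defined until $\tau=T$ or until its actions leave $\mathcal U$, such that
\begin{align}\label{close}
\big\|\,|\hat\psi(\eps^{-4}\tau)|-\eps|\zeta(\tau)|\,\big\|_s\lesssim\eps^3.
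\end{align}
Here $\zeta$ is viewed as a sequence on $\Z^2$, and moduli are taken entry by entry.
\begin{enumerate}
\item[(a)] If $\psi_0=\eps\zeta^0$, then $\zeta(0)=\zeta^0+O(\delta)$ and $\zeta'=X_{\delta^{-1}h+f}(\zeta)+O(\delta)$.
\item[(b)] If {\rm(H2)} holds, one can choose $\psi_0$ supported in $Q_{5M_\Lambda}$ so that $\zeta(0)=\zeta^0+O(\delta^2)$ and, writing $\zeta_j=\sqrt{I_j}e^{i\varphi_j}$,
\[
I'=-\partial_\varphi(f+\delta g)+O(\delta^2),\qquad\varphi'=\delta^{-1}\omega(I)+\partial_If+O(\delta).
\]
Here $g(I,\varphi)$ is smooth and independent of $\delta$, and is a trigonometric polynomial in $\varphi$ with harmonics in $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Proposition \ref{reduction} with $M=5M_\Lambda$ and $\nu=1$, increasing $s$ if necessary, and take \eqref{weak} as a bootstrap assumption. From now on all sequences are supported in $Q_L$. The data will be $\mathcal G$-invariant, so $z^l$ is as well. Write $z^l_k(t)=\eps e^{i\lambda_kt+i\phi(t)}Y_k(\tau)$, with $\dot\phi=2\|z^l\|_0^2$ and $\phi(0)=0$. By Lemma \ref{sextic}, \eqref{finite} becomes
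\[
Y'=X_{\delta^{-1}(Z_4-\|\cdot\|_0^4)+Z_6+\delta Z_8}(Y)+O(\delta^2).
\]

\emph{The other rows.} The weight $\mu=b(b-1)$ vanishes on the rows $b=0,1$ and is positive elsewhere. It satisfies $\mu[\kk]=0$ for every resonant tuple. By \eqref{bracket}, the part $Y^{\rm out}$ of $Y$ off the two rows obeys $\|Y^{\rm out}(\tau)\|_0\lesssim\|Y^{\rm out}(0)\|_0+\delta^2$. Also, no resonant tuple has exactly one entry off the two rows. By Lemma \ref{rows}, the component $u\in\mathcal K$ of $Y$ therefore satisfies
\begin{align}\label{ueq}
u'=X_{\delta^{-1}h+Z_6+\delta Z_8}(u)+O\big(\delta^2+\delta^{-1}\|Y^{\rm out}(0)\|_0^2\big).
\end{align}

\emph{Change of variables.} If $F$ is a monomial of harmonic $m$ times a function of the actions, then $\{F,h\}=i(m\cdot\omega)F$. Let $\chi=\sum F/(im\cdot\omega)$, the sum being over the monomials in (H1). It is real and smooth near $\{u^\perp=0,\ I\in\overline{\mathcal U}\}$, if $\mathcal U$ is small enough. The time $\delta$ flow of $\chi$ turns the Hamiltonian of \eqref{ueq} into
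\[
\delta^{-1}h+f+R_2+\delta g_1+O(\delta^2),\qquad g_1=Z_8+\{Z_6,\chi\}+\tfrac12\{\{h,\chi\},\chi\}.
\]
Here $R_2$ vanishes to second order at $u^\perp=0$, and the error is measured in $C^1$.

In case (b), $g_1|_{u^\perp=0}$ is a sum of terms $g_m(I)e^{im\cdot\varphi}$ with $\sum|m_j|\le12$. We remove those with $m\notin V$ by the time $\delta^2$ flow of $\sum_{m\notin V}g_me^{im\cdot\varphi}/(im\cdot\omega)$. This replaces $g_1$ by $g+R_1$, where $g$ is as in the statement and $R_1$ vanishes at $u^\perp=0$. In both cases let $\Psi={\rm id}+O(\delta)$ be the resulting transformation, and write $u=\Psi(\zeta,\zeta^\perp)$.

\emph{Initial data.} In case (a), $Y(0)=\zeta^0+O(\delta)$, and the error in \eqref{ueq} is $O(\delta)$. In case (b), take
\[
\psi_0=\Pi_{5M_\Lambda}\mathscr T\big(\eps\Psi(\zeta^0,0)\big).
\]
In $\ell^1$ we have
\[
\eps^{-1}\mathscr T\big(\eps\Psi(\zeta^0,0)\big)=\zeta^0+\delta X_\chi(\zeta^0)+\delta X_{\chi_4}(\zeta^0)+O(\delta^2).
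\]
By momentum, the three explicit terms are supported in $Q_{5M_\Lambda}$. Hence $Y(0)=\Psi(\zeta^0,0)+O(\delta^2)$. So $\zeta(0)=\zeta^0+O(\delta^2)$, and the error in \eqref{ueq} is $O(\delta^2)$.

\emph{Conclusion.} The flow of $h$ preserves every action, so $(\|\zeta^\perp\|_0^2)'\lesssim\|\zeta^\perp\|_0^2+\delta\|\zeta^\perp\|_0$. Thus $\zeta^\perp=O(\delta)$. This gives \eqref{close}, and improves \eqref{weak} to $O(\eps^3)$, which closes the bootstrap. In the equation for $\zeta$, the terms $R_2$ and $\delta R_1$ contribute $O(\delta^2)$. The dependence of $\delta^{-1}h$ on $\zeta^\perp$ changes the frequencies by $O(\delta)$ and does not affect the actions. This proves (a) and (b).
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec.proof}

\subsection{The upper bound}
We may assume that $\nu\le1$ and that $s\ge2$ is an integer. Suppose that $\|\Pi_M^\perp\psi\|_0\le\eps^{1+\nu/2}$ on $[0,t_*]$, with $t_*\le\eps^{-4+\nu}$, and apply Proposition \ref{reduction}. By \eqref{separable} and Lemma \ref{sextic}, $H_0$ and $Z_4$ do not contribute to the derivative of $E^2=\mathcal N_{\mu_M}(z^l)$. So \eqref{finite} gives $\frac d{dt}E^2\lesssim\eps^5E$, and $E(0)\lesssim\eps^3$. Therefore
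\[
\|\Pi_M^\perp\psi(t)\|_s\lesssim E(t)+\eps^3\lesssim\eps^3+\eps^5t\lesssim\eps^{1+\nu}.
\]
By continuity we may take $t_*=\eps^{-4+\nu}$, which proves (i).

\begin{remark}
For $s\ge1$, the weight $\mu=1+|a|^{2s}+(\alpha b^2)^s$ also satisfies \eqref{separable}, so $\mathcal N_\mu(z^l)$ changes by $O(\eps^{2+\nu})$. Taking $\eps=\|\psi_0\|_0$ small, we get $\|\psi(t)\|_s^2\le3^s\|\psi_0\|_s^2$ for $t\le\eps^{-4+\nu}$. Thus the exponent $4$ in Theorem \ref{growth} cannot be lowered on any irrational torus.
\end{remark}

\subsection{The lower bound}
By Galilean invariance we may translate all frequencies by $(M-7,0)$, so it suffices to treat $M=7$ with outer modes satisfying $a>7$. Take the representatives
\[
\Lambda=\{(1,0),\ (-1,1),\ (4,0),\ (7,0),\ (8,1)\},
\]
numbered from $1$ to $5$. Let $v=(2,-1,-1,-1,1)$ and $V=\R v$. Since
\[
1+1+8=-1+4+7,\qquad1^2+1^2+8^2=(-1)^2+4^2+7^2,
\]
the monomial $z_{(1,0)}^2z_{(8,1)}\bar z_{(-1,1)}\bar z_{(4,0)}\bar z_{(7,0)}$ is resonant. To find its coefficient in \eqref{Z6}, let $k_3$ be any of the three conjugated indices. The pair $k_1=k_2=(1,0)$ occurs with multiplicity $2$, and the pair $\{(1,0),(8,1)\}$ with multiplicity $4$. By \eqref{omega4} the coefficient is
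\[
-\Big(\frac1{4+\alpha}+\frac19+\frac1{36}\Big)-2\Big(\frac1{18}-\frac1{12}-\frac16\Big)=\frac{\alpha}{4(4+\alpha)}>0.
\]
(It vanishes at $\alpha=0$, as the integrability of the one-dimensional equation predicts.) The only other choice of signs of the first coordinates that conserves momentum is the reflected one, which gives the same term on $\mathcal K$. Hence
\[
f=f_1(I)+c_\alpha(\Xi+\bar\Xi),\qquad\Xi=\zeta_1^2\bar\zeta_2\bar\zeta_3\bar\zeta_4\zeta_5,\qquad c_\alpha>0,
\]
where $f_1$ is a polynomial in the actions. By \eqref{freq},
\begin{align}\label{null}
-2v\cdot\omega(I)=3I_2-I_3-I_4+I_5,\qquad\text{so that}\quad v\cdot\omega(v)=0.
\end{align}

Choose $I^0_1,I^0_3,I^0_4>0$ linearly independent over $\mathbb Q$, and put $I_2^0=(I_3^0+I_4^0)/3$ and $I_5^0=0$. We may assume that $\sum I_j^0\le1$. Let $\Gamma=\{I^0\}$. For $m\in\Z^\Lambda$ we have $m\cdot\omega(I^0)=0$ exactly when $m\in\Z v+\Z e_5$.

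We check (H1). A monomial on $\CC^\Lambda$ has $\sum m_j=0$, so $m\cdot\omega(I^0)=0$ forces $m\in V$. Next consider a resonant monomial that is $\bar u_j$, $j\notin\Lambda$, times a monomial on $\CC^\Lambda$ of harmonic $m$. Then $\sum m_i=1$ and $\sum m_i\lambda_i=\lambda_j$. Suppose that $m\cdot\omega=\omega_j$ at $I^0$, and use \eqref{outer}.
\begin{itemize}
\item If $j^*\in\Lambda$, then $m\in2e_{j^*}-e_5+\Z v$, so $\lambda_j=2\lambda_{j^*}-\lambda_{(8,1)}$. Comparing the coefficients of $\alpha$, the row $b$ of $j$ satisfies $b=2(1-b)-1$, which is impossible.
\item Otherwise $m\in e_5+\Z v$, so $\lambda_j=\lambda_{(8,1)}$. Then $j=(8,1)\in\Lambda$, a contradiction.
\end{itemize}

Apply Proposition \ref{averaging}(a) with $T=1$ and $\zeta_j^0=(I_j^0)^{1/2}$. The datum $\psi_0=\eps\zeta^0$ belongs to $\mathcal D(7,\eps)$. It is a combination of $\cos x$, $e^{iy}\sin x$, $\cos4x$ and $\cos7x$. The derivative $I'$ is bounded, so $I=I^0+O(\tau+\delta)$, and $I$ stays in $\mathcal U$ for a time independent of $\eps$. Moreover $I'\in\R v+O(\delta)$, so \eqref{null} gives $v\cdot\omega(I)=O(\delta)$. Since $\{\Xi,\bar\Xi\}=iI_1^2I_2I_3I_4+O(I_5)$, we find
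\begin{align*}
\Xi'&=i\delta^{-1}(v\cdot\omega)\Xi+\{\Xi,f_1\}+c_\alpha\{\Xi,\bar\Xi\}+O(\delta)\\
&=ic_1+O(|\Xi|+\tau+\delta),
\end{align*}
with a constant $c_1>0$. Thus $\Xi=ic_1\tau+O(\tau^2+\delta)$. As $|\zeta_5|\gtrsim|\Xi|$, \eqref{close} yields
\[
|\hat\psi_{(8,1)}(t)|\ge c\eps^5t-C\eps^3\qquad\text{for }0\le t\le c\eps^{-4}.
\]
On the other hand, for $0\le t\le1$, Duhamel's formula gives
\[
|\hat\psi_{(21,0)}(t)|=|\hat\psi_{(7,0)}(0)|^3\,\frac{|\sin196t|}{196}+O(\eps^5).
\]
So the left side of \eqref{lower} is also at least $c\eps^3$. A convex combination of the two lower bounds proves (ii).\qed

\section{Proof of Theorem \ref{growth}}\label{sec.growth}

Let $N$ be a large even integer, and put $\sigma_0=N^{-s}$, $\sigma_1=1/100$ and $\eta=\sigma_0/100$. Let $\Lambda$ be given by Proposition \ref{cycle}, with $\kappa_0$ to be chosen. As explained before that proposition, we may replace $\alpha$ by $n_0^2\alpha$. By property (i), the map $\omega:\R^\Lambda\to\R^\Lambda$ does not depend on $\kappa_0$. It is invertible by \eqref{freq}.

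\subsection{The channel}
Define
\[
v_n=e_{\mw_{n+1}}-e_{\mw_n}+e_{\mq_n}-e_{\mpp_n}+e_{\mc_n^+}-e_{\mc_n^-},\qquad v=\sum_nv_n,\qquad V={\rm span}\{v_n\}.
\]
The harmonics of $f_0$ are $0$ and $\pm v_n$. The $\mq_n$ coordinates show that the $v_n$ form a basis of the lattice $V\cap\Z^\Lambda$. Let $I^0$ equal $\eta$ at each $\mw_n$, $1$ at each $\mpp_n$ and $\mc_n^-$, and $0$ at each $\mq_n$ and $\mc_n^+$. On the line $I=I^0+\sigma v$ we have
\begin{align}\label{table}
\begin{array}{c|ccccc}
 & \mw_n & \mq_n & \mpp_n & \mc_n^+ & \mc_n^-\\ \hline
I & \eta & \sigma & 1-\sigma & \sigma & 1-\sigma\\
-2\omega & \eta & \sigma & 1-\sigma & 2-\sigma & 1+\sigma
\end{array}
\end{align}
More generally, at $I=I^0+\sum J_mv_m$, the modes $\mq_n,\mpp_n$ contribute $2J_n-1$ to $-2v_n\cdot\omega$, and the modes $\mc_n^\pm$ contribute $1-2J_n$. These cancel, and only $\mw_n,\mw_{n+1}$ remain:
\begin{align}\label{laplace}
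v_n\cdot\omega\Big(I^0+\sum_mJ_mv_m\Big)=-(\mathcal LJ)_n,\qquad(\mathcal LJ)_n=J_n-\tfrac12(J_{n-1}+J_{n+1}).
\end{align}
This matrix $\mathcal L$ is symmetric and nonnegative, with kernel $\R\one$.

We now move the line slightly to obtain (H2). Let $m\in\Z^\Lambda\setminus V$ with $\sum|m_j|\le12$. By \eqref{table}, $-2m\cdot\omega=l_0+l_1\sigma+l_2\eta$ with integers $l_i$ and $|l_1|,|l_2|\le12$. On $[\sigma_0,\sigma_1]$ this function either has no zero or vanishes identically. Choose $I^*$ close to $I^0$ so that $\omega(I^*-I^0)$ lies in $V^\perp$ and is not orthogonal to any of these finitely many $m$. Then (H2) holds for
\[
\Gamma=\{I^*+\sigma v:\ \sigma_0\le\sigma\le\sigma_1\},
\]
and \eqref{laplace} remains true with $I^*$ in place of $I^0$. We may assume that $|I^*_j-I^0_j|\le\eta/2$ for all $j$.

\subsection{Motion along the channel}
Write $I=I^*+\sum J_nv_n$ and $\theta_n=v_n\cdot\varphi$. Then $f$ becomes a function of $(J,\theta)$. On the line \eqref{table}, the two cubic monomials in the $n$-th term of \eqref{f0} have moduli $\eta\sqrt\sigma$ and $(1-\sigma)\sqrt\sigma$, and their phases differ by $\theta_n$. Since $N$ is even, the squares of these moduli cancel in the alternating sum, and $f_0$ equals the function $F_0$ of \eqref{F0}. Take $\kappa_0$ and $I^*-I^0$ small enough. By Proposition \ref{cycle}(iii) and Lemma \ref{orbit}, there is a channel orbit $(\sigma,\vartheta)$ of $f(\sigma\one,\theta)$ on an interval $[0,T]$, along which $\sigma$ increases from $\sigma_0$ to $\sigma_1$. None of these choices depends on $\eps$.

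Choose $\zeta^0$ with $J=\sigma_0\one+\delta J^{(1)}(0)$ and $\theta=\vartheta(0)$, and apply Proposition \ref{averaging}(b). Since $\partial_\varphi(f+\delta g)\in V$, the component of $I-I^*$ orthogonal to $V$ remains $O(\delta^2)$. Write its component in $V$ as $\sum J_nv_n$. By \eqref{laplace}, $(J,\theta)$ satisfies \eqref{model}. Lemma \ref{shadow} then shows that the actions stay in $\mathcal U$ up to time $T$, and that
\[
I(\tau)=I^*+\sigma(\tau)v+O(\delta),\qquad0\le\tau\le T.
\]

\subsection{Growth of the norm}
By \eqref{close},
\[
\eps^{-2}\|\psi(\eps^{-4}\tau)\|_s^2=\sum_{j\in\Lambda}(1+\lambda_j)^sI_j(\tau)+O(\delta).
\]
At $\tau=0$ the modes $\mpp_n,\mc_n^\pm$ have actions at most $2$, and the modes $\mw_n,\mq_n$ have actions at most $2N^{-s}$. At $\tau=T$ the mode $\mq_N$ has action at least $1/200$. For small $\eps$, Proposition \ref{cycle}(ii) gives
\[
\|\psi_0\|_s^2\le C_sND^{2s}\eps^2,\qquad\|\psi(T\eps^{-4})\|_s^2\ge\tfrac1{400}N^sD^{2s}\eps^2,
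\]
where $C_s$ depends only on $s$. Since $s>1$, we can choose $N$ at the outset so that $N^{s-1}\ge400C_sK^2$. Renaming $(C_sND^{2s})^{1/2}\eps$ as $\eps$, and changing $T$ accordingly, proves the theorem.\qed

\begin{proof}[Proof of Corollary \ref{smalllarge}]
Apply Theorem \ref{growth} with $K^2=2^s(A^4+1)$ and $\eps=A^{-1}n^{-s-1}$, where $n$ is a large integer. The function $\tilde\psi=n\psi(n^2t,nx,ny)$ also solves \eqref{NLS}, and $\|\tilde\psi(0)\|_s\le n^{s+1}\eps=1/A$. Let $t=T\eps^{-4}$. Using $\lambda^s\ge2^{-s}(1+\lambda)^s-1$ and conservation of mass, we get
\[
\|\tilde\psi(t/n^2)\|_s^2\ge n^{2s+2}\sum_k\lambda_k^s|\hat\psi_k(t)|^2\ge n^{2s+2}(2^{-s}K^2-1)\eps^2=A^2.\qedhere
\]
\end{proof}

\appendix

\section{Diophantine tori}\label{app.A}

We prove Theorem \ref{dioph} with a modified energy. Stability results on irrational tori often use weights that are constant on clusters of frequencies; see \cite{BFM24,BC25}. Our weight must also have the form required in \eqref{separable}. We therefore let it jump only across well chosen horizontal and vertical lines.

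\begin{lemma}\label{cuts}
Let $\alpha$ be Diophantine. There are $c>0$ and integers $A_j\in[2^j,2^{j+1})$, $j\ge0$, such that
\[
\dist(mA_j+n,\alpha\Z)\ge c(|m|+|n|)^{-3}
\]
for all integers $m\ne0$ and $n$ with $(|m|+|n|)^4\le c2^{j/\tau_0}$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma there is $\xi\in\R$ with $\dist(m\xi+n/\alpha,\Z)\gtrsim(|m|+|n|)^{-3}$ for all $m\ne0$ and all $n$. Dirichlet's theorem gives coprime $p,q$ with $1\le q\le2^j$ and $|q/\alpha-p|\le2^{-j}$. Since $1/\alpha$ is Diophantine with the same exponent, $q\gtrsim2^{j/\tau_0}$. The numbers $(2^j+l)/\alpha$, $0\le l<q$, are $2/q$-dense modulo $1$. So we can choose $A_j$ with $\dist(A_j/\alpha-\xi,\Z)\lesssim2^{-j/\tau_0}$. The triangle inequality gives the claim for small $c$.
\end{proof}

Let $B_j$ be the integers given by the lemma for $1/\alpha$. Fix $M\ge1$, and reset $A_j=B_j=M$ whenever $2^j\le M$. The inequality in the lemma is vacuous for these $j$ once $c$ is decreased. Put $s_1=16\tau_0^2$, let $s\ge s_1+2$, and define
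\[
\mu(a,b)=\sum_{j\ge0}4^{sj}\big(1_{|a|>A_j}+1_{|b|>B_j}\big).
\]
This weight vanishes on $Q_M$ and is comparable to $(1+\lambda_k)^s$ elsewhere.

\begin{lemma}\label{symbol}
For a quartet $\kk$, let $N_1\ge\dots\ge N_4$ be the numbers $1+|k_i|$. Then $|\mu[\kk]|\lesssim|\Omega(\kk)|N_1^sN_2^sN_3^{s_1}$.
\end{lemma}

\begin{proof}
By \eqref{separable} we may assume that $\Omega\ne0$, and then $|\Omega|\gtrsim N_1^{-2\tau_0}$. Momentum gives $N_1\lesssim N_2$. We treat the cuts $A_j$; the argument for the $B_j$ is symmetric. Consider those $j$ for which $1_{|a|>A_j}[\kk]\ne0$. They satisfy $2^j\lesssim N_1$. Let $C$ be a large constant. If $2^j\le CN_3^{8\tau_0}$, then
\[
4^{sj}\lesssim4^{(s-\tau_0)j}N_3^{s_1}\lesssim4^{(s-\tau_0)j}N_1^{2\tau_0}N_3^{s_1}|\Omega|,
\]
and the sum over these $j$ is acceptable.

Suppose that some $j$ has $2^j>CN_3^{8\tau_0}$. We claim that $|\Omega|\gtrsim N_3^{-6}$, which suffices. If the two largest entries are on the same side, then $|\Omega|\ge1$. Otherwise we may assume that they are $k_1$ and $k_3$, and exactly one of $|a_1|,|a_3|$ exceeds $A_j$. Then $0<|a_1-a_3|\le2N_3$ and $a_3=\pm A_j+O(N_3)$. By \eqref{omega4}, $\Omega/2\in mA_j+n+\alpha\Z$, with $m\ne0$ and $|m|+|n|\lesssim N_3^2$. For large $C$, Lemma \ref{cuts} applies and gives the claim.
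\end{proof}

\begin{proof}[Proof of Theorem \ref{dioph}]
Let
\[
\mathcal B(z)=\frac12\sum_{\Omega(\kk)\ne0}\frac{\mu[\kk]}{\Omega(\kk)}z^\kk,
\]
the sum being over quartets. By Lemma \ref{symbol} and Young's inequality, the associated four-linear form converges absolutely and is bounded on $H^s$. By \eqref{bracket} and \eqref{separable}, $\{\mathcal B,H_0\}+\{\mathcal N_\mu,P\}=0$. For small $\|\psi\|_s$, the quantity $\mathcal E=\|\psi\|_0^2+\mathcal N_\mu(\psi)+\mathcal B(\psi)$ is comparable to $\|\psi\|_s^2$. Since $H^s$ is an algebra,
\[
\dot{\mathcal E}=\{\mathcal B,P\}=O(\mathcal E^3).
\]
This proves the first assertion for smooth data, and then for $H^s$ data by approximation.

For the second assertion it suffices to treat $s\ge s_1+2$. Let $\psi_0\in\mathcal D(M,\eps)$, so that $\|\psi(t)\|_s\lesssim\eps$ for $t\le c\eps^{-4}$. Define $z$ by $\Pi_Mz=\Pi_M\psi$ and
\[
z_k=\hat\psi_k-\sum_{\Omega\ne0}\Omega^{-1}S_{k,\Omega}(\Pi_M\psi),\qquad k\notin Q_M.
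\]
The correction is a finite sum of size $O(\eps^3)$. No resonant quartet has exactly one entry outside $Q_M$, so the correction removes the cubic forcing of the outer modes by the inner ones. Thus, in $H^s$,
\[
\dot z=X_{H_0}(z)+O(\eps^3),\qquad\Pi_M^\perp\dot z=\Pi_M^\perp X_{H_0+\tilde P}(z)+O(\eps^5),
\]
where $\tilde P$ is the part of $P$ with at least two entries outside $Q_M$. Let $\tilde{\mathcal B}$ be the corresponding part of $\mathcal B$, and put $\tilde{\mathcal E}=\mathcal N_\mu(z)+\tilde{\mathcal B}(z)$. Since $|\tilde{\mathcal B}(z)|\lesssim\eps^2\|\Pi_M^\perp z\|_s^2$, this is comparable to $\|\Pi_M^\perp z\|_s^2$.

In the derivative of $\tilde{\mathcal E}$ the quartic terms cancel as before. Each remaining term keeps an undifferentiated factor $\Pi_M^\perp z$. Hence $\frac d{dt}\tilde{\mathcal E}\lesssim\eps^5\tilde{\mathcal E}^{1/2}$. As $\tilde{\mathcal E}(0)\lesssim\eps^6$, we obtain \eqref{upper} for $0\le t\le c\eps^{-4}$.
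\end{proof}

\end{document}
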